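\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}\newcommand{\K}{\mathbf K}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\operatorname{Id}}\newcommand{\Dop}{\mathcal D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}

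\title[Reversible metrics of constant negative curvature]{Holomorphic characteristics and complete reversible Finsler metrics of constant negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
By a theorem of Funk and Berwald, a complete reversible Finsler metric of flag curvature $-1$ with straight geodesics is a Hilbert metric. We show that the hypothesis on the geodesics cannot be omitted. In every dimension $n\ge2$, the Hilbert metric of a smooth strongly convex domain deforms into complete reversible metrics of flag curvature $-1$ that are nowhere projectively flat. The deformations depend on $n-1$ functions of $n$ variables, and every isometry between them is projective. On the other hand, straightness is needed only on one open set: a complete simply connected reversible space of curvature $-1$ is either a Hilbert geometry or nowhere projectively flat. Both results come from continuing characteristics to complex time. For $n\ge3$ we also give an algebraic example.
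\end{abstract}

\maketitle

\section{Introduction}

Hilbert's metric on a bounded convex domain $\Omega\subset\R^n$, $n\ge2$, is the classical model of constant negative curvature in Finsler geometry. If the line $x+ty$ meets $\partial\Omega$ at the times $t_-<0<t_+$, this metric is
\begin{equation}\label{eq:hilbert}
 F_\Omega(x,y)=\tfrac12(Q_+-Q_-),\qquad Q_\pm=1/t_\pm .
\end{equation}
Call $\Omega$ \emph{strongly convex} if its boundary is smooth with positive Gauss curvature. Then $F_\Omega$ is a smooth, complete, reversible Finsler metric of flag curvature $\K=-1$. Funk \cite{Funk} and Berwald \cite{Berwald} proved that these properties characterize Hilbert metrics among the \emph{projectively flat} ones, whose geodesics are straight in some chart; see \cite{Troyanov} for a modern account.

Other rigidity theorems in constant curvature need no such hypothesis. On a closed manifold, a metric with $\K=-1$ is Riemannian, by Akbar-Zadeh \cite{AZ}; see also Foulon \cite{Foulon}. So is a reversible metric with $\K=1$, by Bryant \cite{Bryant06} and Kim and Min \cite{KimMin}. This leaves the following question.
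\begin{quote}
Is every complete, simply connected, reversible Finsler manifold with $\K=-1$ a Hilbert geometry?
\end{quote}
To our knowledge it has remained open. The standard examples that are not projectively flat come from Zermelo navigation \cite{ShenK0,BRS} and are not reversible. Bryant's count of local solutions \cite{Bryant02}, made for $\K=1$, concerns an open set of directions and not whole tangent spaces. In dimension two, the closest earlier examples we know are on the dual side: Mounoud and Suhr \cite{MS} found Lorentzian M\"obius strips of nonconstant curvature whose spacelike geodesics all close.

In this paper we answer the question negatively in every dimension, and show that flatness on one open set restores the conclusion. The latter result adapts an idea of Li, Liu and Zhang \cite{LLZ}. Projectively flat metrics of constant curvature are governed by the system $Q_{x^k}=QQ_{y^k}$; see \cite{Shen03,Li}. They observed that, when $\im Q\ne0$, the substitution $z=y+xQ$ converts it into the Cauchy--Riemann equations. From this they deduced analyticity, and then uniqueness from the data on one fibre. Up to the factor $Q$, the new variable is the point of the line $x+ty$ at the complex time $t=1/Q$, and the mechanism is the identity
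\begin{equation}\label{eq:flat-id}
 (\partial_{y^k}-t\,\partial_{x^k})(x+ty)=0 .
\end{equation}
A curved form of this identity appears in the proofs of both results.

First we prescribe the holomorphic characteristics and recover a metric. Write
\[
 x=(s,w),\quad y=(\sigma,\eta)\quad\text{in }\R\times\R^{n-1},
 \qquad \cS=\{s<0\}.
\]
Let $\cV$ be the space of smooth maps $v:\R\times\R^{n-1}\to\R^{n-1}$ such that $v(\tau,\cdot)=0$ for $\tau$ outside a compact interval $I\subset(0,\infty)$, and such that $\sigma^{-3}v(\tau,\xi/\sigma)$ extends smoothly to $(\sigma,\xi)\ne0$. It contains all smooth maps with compact support in $\{\tau>0\}$. It also contains the finite sums of terms
\[
 \phi(\tau)\frac{p(w)}{(1+|w|^2)^k},\qquad
 \phi\in C_c^\infty(0,\infty),\quad p\text{ a polynomial map of degree }\le 2k-3,
\]
which we call \emph{rational} data. The geodesics will be graphs $w=\psi(s)$, where $\psi$ is holomorphic in the upper half-plane and $\im\psi=v(\tau,\re\psi)$ on the real axis.

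\begin{mainthm}\label{thmA}
Let $n\ge2$, let $\Omega$ be a bounded strongly convex domain with $\overline\Omega\subset\cS$, and let $0\ne v\in\cV$. For small $|\varepsilon|$ there is a smooth family of complete reversible Finsler metrics $F=F_{\Omega,\varepsilon v}$ on $\Omega$ with $\K=-1$ and $F_{\Omega,0}=F_\Omega$, such that:
\begin{enumerate}
\item[(i)] if $\varepsilon\ne0$, then $F$ is not projectively flat on any nonempty open set, in any chart;
\item[(ii)] $|F/F_\Omega-1|\le C|\varepsilon|$ on the whole slit tangent bundle, with $C=C(\Omega,v)$;
\item[(iii)] $F(x,y)=F_\Omega(x,y)$ whenever the line $x+\R y$ misses the support of $v$;
\item[(iv)] $F$ is real analytic if $\partial\Omega$ is real analytic and $v$ is rational.
\end{enumerate}
\end{mainthm}

Thus the answer is negative even for real-analytic metrics that are arbitrarily close to hyperbolic space in the bi-Lipschitz sense. Nonlinear boundary problems of this kind were used by LeBrun and Mason \cite{LM1,LM2} for Zoll and self-dual structures, and by Manakov and Santini \cite{MaSa} for the heavenly equation. Here the boundary condition is changed only outside $\overline\Omega$, so that one holomorphic curve serves both orientations of a geodesic.

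Hilbert metrics depend on one function of $n-1$ variables. Our second result shows that the much larger freedom in $v$ is not absorbed by diffeomorphisms.

\begin{mainthm}\label{thmB}
Every isometry between two metrics $F_{\Omega_1,v_1}$ and $F_{\Omega_2,v_2}$ given by Theorem~\ref{thmA} is the restriction of a projective transformation. If $\Omega_1=\Omega_2$ has no projective symmetry except the identity, the two metrics are isometric only when $v_1=v_2$.
\end{mainthm}

In the opposite direction, we show that the geodesics of any smooth reversible metric with $\K=-1$ extend holomorphically (Theorem~\ref{thm:tube}). This leads to a unique continuation theorem that strengthens the result of Funk and Berwald.

\begin{mainthm}\label{thmC}
Let $F$ be a smooth reversible Finsler metric with $\K=-1$ on a connected manifold $M$ of dimension $n\ge2$. If $F$ is projectively flat on some nonempty open set, then it is projectively flat near every point. If moreover $M$ is complete and simply connected, it is isometric to a Hilbert geometry.
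\end{mainthm}

By Theorem~\ref{thmA}(iii), the metric itself need not be analytic, and straightness on an open cone of directions at every point is not enough. A linear analogue of Theorem~\ref{thmC} is the support theorem of Boman and Quinto \cite{BQ}. We do not claim to list all the metrics that are nowhere projectively flat.

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:real} builds a metric from any spray that satisfies a curved form of \eqref{eq:flat-id}. Section~\ref{sec:holo} constructs such sprays and proves Theorems~\ref{thmA} and~\ref{thmB}. Theorem~\ref{thmC} is proved in Section~\ref{sec:cont}. Section~\ref{sec:example} gives an algebraic example for $n\ge3$, whose construction uses only Sections~\ref{sec:prelim} and~\ref{sec:real}.

\section{Preliminaries}\label{sec:prelim}

Our conventions are those of \cite{BCS,ShenBook}. Finsler metrics are smooth and strongly convex off the zero section, and isometries are diffeomorphisms preserving them.

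A \emph{spray} on a domain of $\R^n$ is an equation $\ddot x+2G(x,\dot x)=0$, with $G$ smooth for $y\ne0$ and positively two-homogeneous. It is \emph{reversible} if $G(x,-y)=G(x,y)$. We write $\gamma(t;x,y)$ for the geodesic with initial data $(x,y)$. Jacobi fields are the solutions of the linearized equation. The horizontal derivatives and the curvature are
\[
 \delta_k=\partial_{x^k}-G^j_{y^k}\partial_{y^j},\qquad
 \Dop=y^k\delta_k,\qquad
 R^i{}_k=2G^i_{x^k}-\Dop(G^i_{y^k})-G^i_{y^j}G^j_{y^k}.
\]
If $P$ is positively one-homogeneous, the spray $\tilde G=G+Py$ has the same geodesics up to parametrization, and by \cite[Ch.~12]{ShenBook}
\begin{equation}\label{eq:change}
 \tilde R^i{}_k=R^i{}_k+\Xi\,\delta^i_k
 +\bigl(3\delta_kP-3PP_{y^k}+\Xi_{y^k}\bigr)y^i,
 \qquad \Xi=P^2-\Dop P .
\end{equation}
A metric $F$ has $\K=-1$ when its spray has curvature $-F^2\delta^i_k+FF_{y^k}y^i$.

The curved form of \eqref{eq:flat-id} is
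\begin{equation}\label{eq:star}
 (\partial_{y^k}-t\,\delta_k)\,\gamma(t;x,y)=0 ,
\end{equation}
where the derivatives are taken at fixed $t$.

\begin{lemma}\label{lem:divide}
Suppose that, for a dense set of initial data, $Y(t)/t$ is a Jacobi field whenever $Y$ is a Jacobi field with $Y(0)=0$. Then \eqref{eq:star} holds. Moreover, \eqref{eq:star} implies $R^i{}_k=0$.
\end{lemma}

\begin{proof}
We have $\gamma=x+ty-t^2G-\frac13t^3\Dop G+O(t^4)$. Hence $t^{-1}\gamma_{y^k}$ and $\delta_k\gamma$ both have value $e_k$ and derivative $-G_{y^k}$ at $t=0$. On the dense set both are Jacobi fields, so they agree, and \eqref{eq:star} follows by continuity.

The coefficient of $t^3$ in \eqref{eq:star} gives $(\Dop G)_{y^k}=3\delta_kG$. Since
$(\Dop G)_{y^k}=\Dop(G_{y^k})+G_{x^k}-2G^j_{y^k}G_{y^j}$, this is $R^i{}_k=0$.
\end{proof}

If a diffeomorphism $\Phi$ takes the geodesics of $G_1$ to reparametrized geodesics of $G_2$, the chain rule gives
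\begin{equation}\label{eq:wedge}
 \bigl(\dd^2\Phi(y,y)-2\,\dd\Phi\,G_1(x,y)+2G_2(\Phi(x),\dd\Phi\,y)\bigr)\wedge\dd\Phi\,y=0 .
\end{equation}
In particular, if $G$ is projectively flat near $x$, then $G(x,y)\wedge y$ is a cubic polynomial in $y$. We also use the fundamental theorem of projective geometry: for $n\ge2$, a diffeomorphism between domains of $\R^n$ that takes segments to segments is projective.

Three classical facts from complex analysis enter in Section~\ref{sec:cont}; see \cite{Hormander,Rudin}.
\begin{enumerate}
\item[(NN)] A smooth almost complex structure whose $(0,1)$-bundle is involutive comes from a complex manifold structure.
\item[(EW)] A function that is holomorphic on a local wedge with edge in $\R^n\subset\C^n$, continuous up to the edge and real there, extends holomorphically to a neighbourhood of the edge.
\item[(LE)] Let $\chi$ be smooth and real near $q$, with $\dd\chi(q)\ne0$. If its Levi form is positive on some complex tangent vector of the level set at $q$, then functions holomorphic on the side $\chi>\chi(q)$ near $q$ extend to a neighbourhood of $q$.
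\end{enumerate}

\section{Real characteristics and metric reconstruction}\label{sec:real}

We now carry formula \eqref{eq:hilbert} over to sprays satisfying \eqref{eq:star}. The use of solutions of $\delta_kQ=QQ_{y^k}$ in projective changes is standard; see \cite[Ch.~12]{ShenBook}.

Let $G$ be a reversible spray near the closure of a smoothly bounded domain $\Omega$. We call $\Omega$ \emph{$G$-convex} if each geodesic starting in $\Omega$ first meets $\partial\Omega$, transversally, at a finite time $t_+(x,y)>0$, and if each $1/t_+(x,\cdot)$ is a Minkowski norm. We then put
\begin{equation}\label{eq:F}
 t_-(x,y)=-t_+(x,-y),\qquad Q_\pm=1/t_\pm,\qquad F=\tfrac12(Q_+-Q_-).
\end{equation}
By reversibility, $t_-$ is the backward exit time.

\begin{proposition}\label{prop:metric}
If $G$ satisfies \eqref{eq:star} and $\Omega$ is $G$-convex, then $F$ is a complete reversible Finsler metric with $\K=-1$. Its geodesics are those of $G$, and its arclength along them is
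\begin{equation}\label{eq:length}
 \tfrac12\log\frac{t-t_-}{t_+-t}+\mathrm{const}.
\end{equation}
\end{proposition}

\begin{proof}
The exit times are smooth by transversality. The function $F(x,y)=\frac12\bigl(Q_+(x,y)+Q_+(x,-y)\bigr)$ is an average of Minkowski norms, so it is a reversible Finsler metric.

Let $\varphi$ be a defining function of $\Omega$, and apply $\partial_{y^k}-t_\pm\delta_k$ to the equation $\varphi(\gamma(t_\pm;x,y))=0$. By \eqref{eq:star}, only the derivative of the exit time contributes:
\[
 \dd\varphi(\dot\gamma)\,\bigl((t_\pm)_{y^k}-t_\pm\delta_kt_\pm\bigr)=0 .
\]
Therefore $\delta_kQ_\pm=Q_\pm(Q_\pm)_{y^k}$. With $P=\frac12(Q_++Q_-)$ this reads
\begin{equation}\label{eq:system}
 \delta_kF=(PF)_{y^k},\qquad \delta_kP=PP_{y^k}+FF_{y^k}.
\end{equation}
For $\tilde G=G+Py$, the first equation says $\tilde\delta_kF=0$. Differentiating $\tilde\Dop F^2=0$ in $y^k$ then gives the Euler--Lagrange equation $\tilde\Dop\bigl((F^2)_{y^k}\bigr)=(F^2)_{x^k}$. So $\tilde G$ is the spray of $F$. The second equation gives $\Xi=-F^2$. Since $R^i{}_k=0$, formula \eqref{eq:change} yields $\K=-1$.

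Finally, along a geodesic $2F(\gamma,\dot\gamma)=(t_+-t)^{-1}+(t-t_-)^{-1}$. This proves \eqref{eq:length}, and the length is infinite in both directions.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\Omega$ be bounded and strongly convex. Let $G_\varepsilon$ be reversible sprays near $\overline\Omega$, depending smoothly on $\varepsilon$, with $G_0=0$. For small $|\varepsilon|$ the domain $\Omega$ is $G_\varepsilon$-convex, and \eqref{eq:F} satisfies $|F/F_\Omega-1|\le C|\varepsilon|$.
\end{lemma}

\begin{proof}
Choose a compact convex neighbourhood $N$ of $\overline\Omega$ in the domain of the sprays, and a defining function $\varphi$ whose Hessian is at least $2c>0$ on $N$. For $x\in\overline\Omega$ and $x+y\in N$, Taylor's formula gives
\[
 \gamma(1;x,y)=x+y+\varepsilon|y|^2E(\varepsilon,x,y/|y|,|y|)
\]
with $E$ smooth. The last term is $C^1$ in $y$, and for $y\ne0$ its derivatives of order at most two are uniformly $O(\varepsilon)$.

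Hence, for small $|\varepsilon|$ and all $x\in\Omega$, the function $f_x(y)=\varphi(\gamma(1;x,y))$ on $N-x$ has Hessian at least $c$ away from $0$. It is negative at $0$ and positive on the boundary. So it has one simple zero on each ray, and $\{f_x<0\}$ is strongly convex. The gauge of this set is $1/t_+(x,\cdot)$, which proves $G_\varepsilon$-convexity.

Let $|y|=1$, and let $t_0>0$ be the zero of $\varphi(x+ty)$. The convex function $\varphi(x+ty)-ct(t-t_0)$ is negative at $0$ and vanishes at $t_0$. Thus $|\varphi(x+ty)|\ge ct|t-t_0|$ for $t>0$. At $t=t_+$ the left side is $O(\varepsilon t_+^2)$, so $|t_0/t_+-1|\le C|\varepsilon|$. Applying this to $y$ and $-y$ proves the estimate.
\end{proof}

\section{Holomorphic characteristics and one-fibre determination}\label{sec:holo}

We construct a spray $G_v$ from each $v\in\cV$ with $L:=\sup\|\partial_wv\|<1$. Every element of $\cV$ has finite $L$, so its small multiples qualify. Identity \eqref{eq:star} will hold because the linearized boundary condition survives division by a real function.

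\subsection{The boundary value problem}

Let $\cB$ consist of the maps $\rho\in H^1(\R,\R^{n-1})$ that vanish outside $I$. The Cauchy integral
\[
 \cC\rho(\zeta)=\frac1\pi\int_I\frac{\rho(\tau)}{\tau-\zeta}\,\dd\tau
\]
extends continuously to the closed upper half-plane, with boundary value $\cH\rho+i\rho$. Here $\cH$ is the Hilbert transform up to sign. It is an isometry of $L^2$ and commutes with translations.

Let $\cA$ be the space of holomorphic maps $\psi:\C\setminus I\to\C^{n-1}$ that are real on $\R\setminus I$, grow at most linearly, and extend continuously to the closed upper half-plane with $\im\psi|_\R\in\cB$. For fixed $s<0$, these are exactly the maps
\begin{equation}\label{eq:psi}
 \psi(\zeta)=w+b(\zeta-s)+(\zeta-s)^2\cC\rho(\zeta),
 \qquad w,b\in\R^{n-1},\quad\rho\in\cB .
\end{equation}
Indeed, take $w=\psi(s)$, $b=\psi'(s)$ and $\rho=\im\psi/(\tau-s)^2$. The difference of the two sides is then entire by reflection, grows at most linearly, and has a double zero.

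A \emph{$v$-line} is a map $\psi\in\cA$ with
\begin{equation}\label{eq:RH}
 \im\psi(\tau)=v(\tau,\re\psi(\tau)),\qquad\tau\in I .
\end{equation}
Let $\hat v(\tau,\sigma,\xi)$ be the smooth extension of $v(\tau,\xi/\sigma)$. For $b=\eta/\sigma$, condition \eqref{eq:RH} becomes
\begin{equation}\label{eq:fixed}
 \rho(\tau)=(\tau-s)^{-2}\,\hat v\bigl(\tau,\sigma,\;\sigma w+(\tau-s)\eta+\sigma(\tau-s)^2\cH\rho(\tau)\bigr),\qquad\tau\in I.
\end{equation}
Since $\tau-s\ne0$ on $I$, this equation also makes sense in the \emph{vertical} directions $\sigma=0$, $\eta\ne0$.

\begin{lemma}\label{lem:solve}
For $x\in\cS$ and $y\ne0$, equation \eqref{eq:fixed} has a unique solution $\rho_{x,y}\in\cB$. It depends only on $x$ and $\R y$, and it equals $\sigma^3$ times a smooth $\cB$-valued function of $(x,y)$. It is real analytic in $(x,y)$ if $v$ is rational. For the data $\varepsilon v$, $|\varepsilon|<1$, it is jointly smooth in $(\varepsilon,x,y)$.
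\end{lemma}

\begin{proof}
For $\sigma=0$ the only solution is $\rho=0$. For $\sigma\ne0$ the equation has the form $\rho=f(\tau,\cH\rho)$, where $f(\tau,\theta)$ is smooth, vanishes for $\tau\notin I$, and satisfies
\[
 \|\partial_\theta f\|\le L,\qquad|\partial_\tau f|\le C(1+|\theta|).
\]
The right side is a contraction of $L^2$, so there is one solution in $L^2$. For $|h|\le1$ it satisfies
\[
 \|\rho(\cdot+h)-\rho\|_2\le L\|\rho(\cdot+h)-\rho\|_2+C'|h|(1+\|\rho\|_2),
\]
and hence $\rho\in\cB$. The equation is unchanged when $y$ is multiplied by a nonzero real number.

Composition with a smooth function is a smooth operation on the Banach algebra $H^1(I)$. So the right side of \eqref{eq:fixed} is smooth in $\rho$ and in all parameters. For rational $v$ it is built from algebra operations and the inversion of a nowhere vanishing function, so it is analytic.

The linearized operator is $\Id-A\cH$. Here $A=0$ if $\sigma=0$, and otherwise
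\begin{equation}\label{eq:A}
 A(\tau)=\partial_wv(\tau,\re\psi(\tau)),\qquad A\in H^1,\quad\|A\|_\infty\le L .
\end{equation}
If $g=(\Id-\lambda A\cH)\rho$ with $\rho\in\cB$ and $0\le\lambda\le1$, then
\[
 (1-L)\|\rho\|_2\le\|g\|_2,\qquad
 (1-L)\|\rho'\|_2\le\|g'\|_2+\|A'\|_2\|\rho\|_2^{1/2}\|\rho'\|_2^{1/2}.
\]
Thus $\|\rho\|_{H^1}\le C\|g\|_{H^1}$ uniformly in $\lambda$. By the method of continuity, $\Id-A\cH$ is invertible on $\cB$. The implicit function theorem and uniqueness now give the stated regularity, including at $\sigma=0$. The factor $\sigma^3$ is inherited from $\hat v$.
\end{proof}

\subsection{The spray}

Define
\begin{equation}\label{eq:G}
 G_v(x,y)=-\bigl(0,\ \sigma^2\,\cC\rho_{x,y}(s)\bigr).
\end{equation}
By Lemma~\ref{lem:solve}, this is a reversible spray on $\cS$, and $G_v=O(\sigma^5)$ near every vertical direction.

\begin{proposition}\label{prop:spray}
The geodesics of $G_v$ are
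\begin{equation}\label{eq:geod}
 \gamma(t;x,y)=x+ty+\bigl(0,\ \sigma^2t^2\,\cC\rho_{x,y}(s+\sigma t)\bigr),\qquad s+\sigma t<0,
\end{equation}
and they satisfy \eqref{eq:star}.
\end{proposition}

\begin{proof}
Formula \eqref{eq:geod} is clear for $\sigma=0$. For $\sigma\ne0$ it is the graph $(\zeta,\psi(\zeta))$, $\zeta=s+\sigma t$, of the $v$-line with $\psi(s)=w$ and $\psi'(s)=\eta/\sigma$. It solves the geodesic equation at $t=0$. By uniqueness, the initial data at any other point of the graph produce the same $v$-line. So the equation holds for all $t$.

Keep $\sigma\ne0$, and let $\mathcal T$ be the space of $h\in\cA$ with $\im h=A\re h$ on $I$, where $A$ is given by \eqref{eq:A}. If $h\in\mathcal T$ and $h(s)=h'(s)=0$, then $h=(\zeta-s)^2\cC\rho$ with $\rho=A\cH\rho$, so $h=0$. The derivatives of $\psi$ with respect to $(w,b)$ lie in $\mathcal T$ and realize all values of $(h(s),h'(s))$. Hence they exhaust $\mathcal T$, and the Jacobi fields along $\gamma$ are
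\[
 Y(t)=(c_0+c_1t)\,\dot\gamma(t)+\bigl(0,h(s+\sigma t)\bigr),\qquad c_0,c_1\in\R,\quad h\in\mathcal T .
\]
If $Y(0)=0$, then $c_0=0$ and $h(s)=0$. Since $\zeta-s$ is real and nonzero on $I$, the quotient $\sigma h/(\zeta-s)$ again belongs to $\mathcal T$. So $Y(t)/t$ is a Jacobi field, and Lemma~\ref{lem:divide} applies.
\end{proof}

\begin{proposition}\label{prop:fibre}
For any $x\in\cS$, the germs of the unparametrized geodesics of $G_v$ through $x$ determine $v$. In particular, if they are all straight, then $v=0$.
\end{proposition}

\begin{proof}
By analytic continuation, the germs determine all $v$-lines with $\psi(s)=w$. Fix $\tau\in I$. Then
\[
 \re\psi(\tau)=w+(\tau-s)b+(\tau-s)^2\cH\rho_{x,(1,b)}(\tau).
\]
The last term is continuous and bounded in $b$, because $\rho_{x,y}$ is continuous on the compact space of directions. By Brouwer's theorem, $\re\psi(\tau)$ takes every value in $\R^{n-1}$. Now \eqref{eq:RH} determines $v(\tau,\cdot)$.
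\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Apply Lemma~\ref{lem:convex} and Propositions~\ref{prop:metric} and~\ref{prop:spray} to $G_{\varepsilon v}$. This gives the metrics and (ii). If a line misses the support of $v$, then $\rho=0$ solves \eqref{eq:fixed}, and (iii) follows. In case (iv) the spray is analytic, so the exit times are analytic by transversality.

If the metric is projectively flat near $x$, then $G_{\varepsilon v}\wedge y$ is a cubic polynomial in $y$ at each nearby point. It is $O(\sigma^5)$, so it vanishes. Thus the geodesics near $x$ are straight in the given coordinates, and $\varepsilon v=0$ by Proposition~\ref{prop:fibre}.
\end{proof}

\subsection{Isometries}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\Phi:\Omega_1\to\Omega_2$ be an isometry. To see that it is projective, it suffices to show that the cubic $\dd^2\Phi(y,y)\wedge\dd\Phi\,y$ vanishes at each point $x$. If $v_1=v_2=0$, this is \eqref{eq:wedge}. Otherwise we may assume $v_1\ne0$, after replacing $\Phi$ by its inverse.

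Suppose that $y_0\ne0$ and $\dd\Phi_x\,y_0$ are both vertical. By \eqref{eq:wedge} the cubic is $O(|y-y_0|^5)$, so it is zero. For $n\ge3$ such a vector exists, because two hyperplanes have a common line.

For $n=2$, let $f$ be the first component of $\Phi$. We must show $f_w(x)=0$. By \eqref{eq:length}, $\Phi$ changes the parameter of each spray geodesic by a M\"obius transformation. So $f\circ\gamma$ is a M\"obius function of $t$ or a constant, and it satisfies $2\dot f\dddot f=3\ddot f^2$. By \eqref{eq:geod} and Lemma~\ref{lem:solve}, the quartic
\[
 2\,\dd f(y)\,\dd^3f(y,y,y)-3\,\dd^2f(y,y)^2
\]
is $O(\sigma^5)$, and hence zero, at every point. It follows that $\dd^2f_x(y,y)=-2\,\dd f_x(y)\,\lambda(y)$ for a linear form $\lambda$. It also follows that $f$ is M\"obius near $x$ on each line through $x$ with $\dd f_x(y)\ne0$. Therefore
\[
 f(x+y)=f(x)+\frac{\dd f_x(y)}{1+\lambda(y)}\qquad\text{for small }y.
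\]
Suppose $f_w(x)\ne0$. Then, near $x$, the coordinate $w$ is a rational function of $s$ and $f$. Since $f$ is rational in $s$ along each $v_1$-line through $x$, each of these lines is a real rational function. It thus has $\rho=0$ and is straight. Proposition~\ref{prop:fibre} gives $v_1=0$, a contradiction.

Under the last hypothesis of the theorem, $\Phi$ is the identity. Then the two metrics have the same geodesics, and $v_1=v_2$ by Proposition~\ref{prop:fibre}.
\end{proof}

\section{Analyticity and continuation of projective flatness}\label{sec:cont}

In this section $F$ is any smooth reversible metric with $\K=-1$ on a connected manifold $M$. We first turn the analogue of \eqref{eq:flat-id} into Cauchy--Riemann equations. We then extend a projective chart by holomorphic continuation.

\subsection{Holomorphic extension of geodesics}

Let $\Sigma$ be the unit tangent bundle and $\cX$ the geodesic vector field. For $u\in\Sigma$, let $c_u$ be the geodesic with initial velocity $u$. Choose, locally in $u$, a basis $\nu_1,\dots,\nu_{n-1}$ of the $g_u$-orthogonal complement of $u$, and extend it in parallel along $c_u$. Since $\K=-1$, the fields $\cosh t\,\nu_j(t)$ and $\sinh t\,\nu_j(t)$ are Jacobi fields. They define vector fields $H_j$ and $V_j$ on $\Sigma$. These form a frame together with $\cX$, and the $V_j$ span the tangent spaces of the fibres.

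For small real $t$, the vector fields
\begin{equation}\label{eq:fields}
 \cX-\partial_t,\qquad \cosh t\,V_j-\sinh t\,H_j
\end{equation}
span the kernel of the differential of $(u,t)\mapsto c_u(t)$. So they span an involutive distribution. Involutivity means that certain wedge products vanish, and these are entire in $t$. It therefore persists for complex $t$.

Write the nonzero vectors of
\[
 X=\{y\in TM:F(y)<\pi/2\}
\]
as $ru$ with $u\in\Sigma$, and put $t=ir$. The fields become
\begin{equation}\label{eq:CR}
 \cX+i\partial_r,\qquad \cos r\,V_j-i\sin r\,H_j .
\end{equation}
They span the $(0,1)$-bundle of a complex structure on $X\setminus M$. This is the adapted complex structure of \cite{GS,LS}; see \cite{DK} for analytic Finsler metrics. The next proof is a version of the blow-down argument of \cite{LM1}.

\begin{theorem}\label{thm:tube}
The space $X$ has a complex manifold structure extending this one, and $y\mapsto-y$ is antiholomorphic. Near each point of $M$ there are holomorphic coordinates $z$ that are real exactly on $M$ and restrict to a smooth chart $x$ of $M$. In them, $z(ru)=x+iru+O(r^2)$ is smooth in $(u,r)$ for $r\ge0$. The curves
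\[
 c_u(t+ir):=r\,\dot c_u(t)
\]
are holomorphic for small $t+ir$ and depend smoothly on $u$.
\end{theorem}

\begin{proof}
Work in a chart of $M$. By Borel's lemma there is a smooth $\C^n$-valued function $Z(u,r)$ whose Taylor series at $r=0$ is $\sum_k(ir)^kc_u^{(k)}(0)/k!$. The fields \eqref{eq:fields} annihilate $c_u(t)$, so the fields \eqref{eq:CR} annihilate $Z$ to infinite order at $r=0$. Applied to $\bar Z$, they give $2u+O(r)$ and $-2ir\nu_j+O(r^2)$. These vectors form a matrix whose inverse has at most a simple pole at $r=0$.

Since $Z=x+iru+O(r^2)$, the map
\[
 (u,r)\longmapsto\bigl(\re Z,\ \im Z/|\im Z|,\ |\im Z|\bigr)
\]
is a diffeomorphism of manifolds with boundary near $r=0$, over a smaller chart. So $Z$ is a topological chart of $X$, smooth off $M$. In this chart the $(0,1)$-bundle is spanned by fields $\partial_{\bar Z^j}+\mu_j^k\partial_{Z^k}$, where $\mu$ is smooth in polar coordinates and vanishes to infinite order at $\im Z=0$. Such a function is smooth in $Z$. The structure thus extends smoothly across $M$, and (NN) gives holomorphic charts.

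A continuous function that is holomorphic off a smooth submanifold of positive codimension is holomorphic, by Morera's theorem. Hence the charts are compatible.

By reversibility, $u\mapsto-u$ takes $\cX,H_j,V_j$ to $-\cX,H_j,-V_j$. So it takes the span of \eqref{eq:CR} to its conjugate, and $y\mapsto-y$ is antiholomorphic. Linearizing this involution gives the coordinates $z$. The expansion of $z$ follows from that of $Z$, since $\mu=0$ on $M$.

Finally, $t+ir\mapsto r\dot c_u(t)$ is holomorphic for $r>0$ by \eqref{eq:CR}, and for $r<0$ by the involution. It is continuous across $r=0$ together with all its $u$-derivatives, and Morera's theorem applies again.
\end{proof}

\subsection{Unique continuation}

We need one classical formula. In a projectively flat chart the spray is $Py$, and Berwald's equations \cite{Berwald,Shen03} say that $Q_\pm=P\pm F$ satisfy $Q_{x^k}=QQ_{y^k}$. Along $x+\tau y$ they therefore equal $Q_\pm/(1-\tau Q_\pm)$, with $Q_\pm=Q_\pm(x,y)$. The arclength $t$ satisfies
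\begin{equation}\label{eq:mobius}
 e^{2t}=\frac{1-\tau Q_-}{1-\tau Q_+}.
\end{equation}
Thus $e^{2t}$ is a projective parameter on each geodesic.

Let $U$ be the open set of points near which $F$ is projectively flat, and suppose $\varnothing\ne U\ne M$. There is a coordinate ball $B\subset U$ with a boundary point $x_0\notin U$. The flat charts on $B$ have projective transition maps, so they give a developing map $\Psi_B:B\to\RP^n$. We show in five steps that $x_0\in U$. Step 1 extends $\Psi_B$ analytically past $x_0$. Steps 2--4 extend it over entire complex half-lines, and Step 5 shows that their images are straight.

\medskip
\paragraph{\bf Step 1: an analytic chart at $x_0$.}
Choose an outward unit vector $u_1$ at $x_0$, transversal to $\partial B$, and a small $t_1>0$. For $u$ near $u_1$ and $t$ near $-t_1$, the point $\Psi_B(c_u(t))$ is a projective function of $e^{2t}$. It extends to a map $\Psi(u,t)\in\CP^n$ defined for all complex $t$. By analytic continuation, $\Psi$ is annihilated by \eqref{eq:fields}.

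At $t=0$ this gives $V_j\Psi=0$, so $\Psi(u,0)$ is a smooth function $\Psi_0$ of the base point. If the base point lies in $B$, so does $c_u([-t_1,0])$, by transversality. Hence $\Psi_0=\Psi_B$ on $B$ near $x_0$.

The map $\Psi_0$ takes the geodesics from $x_1=c_{u_1}(-t_1)$ to the projectively parametrized lines through $\Psi_B(x_1)$. Both families are polar coordinate systems away from their centres. So $\Psi_0$ is a local diffeomorphism at $x_0$.

The map $ru\mapsto\Psi(u,ir)$ is holomorphic and has the real boundary values $\Psi_0$. By Theorem~\ref{thm:tube}, its domain contains a wedge in the coordinates $z$. By (EW), $\Psi_0$ is holomorphic on a neighbourhood of $x_0$ in $X$. Thus there is $t_0>0$ such that $\Psi_0(c_u(t))$ is holomorphic for $|t|<t_0$ whenever $u$ is based near $x_0$. This map is also annihilated by \eqref{eq:fields}.

By compactness of the unit sphere at $x_0$, it suffices to prove the following for each unit vector $u_0$ at $x_0$: the curve $\Psi_0\circ c_u$ lies in a line for all $u$ near $u_0$. If $u_0$ is transversal to $\partial B$, these geodesics enter $B$, and the claim follows from analyticity in $t$. From now on $u_0$ is tangent to $\partial B$.

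\medskip
\paragraph{\bf Step 2: coordinates near $u_0$.}
Choose $\nu_1$ pointing out of $B$ and the other $\nu_j$ tangent to $\partial B$. Take a hypersurface $\cU\subset\Sigma$ through $u_0$ with coordinates $(a,b)\in\R^{n-1}\times\R^{n-1}$, such that $\partial_{a_j}=-V_j$ and $\partial_{b_j}=H_j$ at $u_0=(0,0)$. Put
\[
 \zeta=-\coth t,\qquad h=\im\zeta,\qquad\C_+=\{h>0\}.
\]
Then $\zeta$ is a projective parameter, $t=0$ corresponds to $\zeta=\infty$, and $\partial_t=(\zeta^2-1)\partial_\zeta$. Divide the second family in \eqref{eq:fields} by $-\sinh t$, and subtract multiples of $\cX-\partial_t$ to make it tangent to $\cU\times\C$. We obtain fields
\begin{equation}\label{eq:L}
 L_j=B_j-\zeta A_j+p_j(\zeta)\,\partial_\zeta .
\end{equation}
Here $A_j,B_j$ is a real frame of $\cU$ equal to $\partial_{a_j},\partial_{b_j}$ at the origin, and the $p_j$ are polynomials with smooth real coefficients. The $L_j$ and $\partial_{\bar\zeta}$ span the $(0,1)$-bundle of a complex structure on $\cU\times\C_+$.

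Fix $R\ge3$ so that $|\zeta|>R-1$ corresponds to values $|t|<t_0$. A small constant $\kappa>0$, depending only on $R$, will be chosen in Step 3. Put $\delta=\kappa/(100R)$.

Replace $(a,b)$ by $\varepsilon(a,b)$ and multiply $L_j$ by $\varepsilon$. On $|(a,b)|<2$ the new fields have the form \eqref{eq:L}, depend smoothly on $\varepsilon$, and reduce at $\varepsilon=0$ to
\begin{equation}\label{eq:model}
 L_j=\partial_{b_j}-\zeta\,\partial_{a_j}.
\end{equation}
We choose $\varepsilon>0$ last. When it is small, the vectors with $b_1<-\delta/2$ are based in $B$. For these vectors $\Psi_0\circ c_u$ extends to a projective parametrization of a line by $\zeta\in\CP^1$. We thus have a holomorphic map $f=\Psi_0(c_u(t))$ into $\CP^n$ on
\[
 W=\{b_1<-\delta/2\}\cup\{|\zeta|>R-1\}\subset\{|(a,b)|<2\}\times\C_+ .
\]
It is continuous up to $h=0$ and $\zeta=\infty$, with boundary values in $\RP^n$.

A projectively parametrized line depends continuously on its two-jet at $t=0$. So, as $\varepsilon\to0$, $f$ converges uniformly to a single parametrized line. Remove from $\CP^n$ a hyperplane meeting this line only at a parameter with $h<0$. For small $\varepsilon$ we may then regard $f$ as a bounded map into $\C^n$.

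\medskip
\paragraph{\bf Step 3: a barrier.}
Write $b=(b_1,b')$, and set
\begin{gather*}
 D=\bigl\{-\delta\le b_1\le\tfrac12,\quad|a|^2+|b'|^2\le1,\quad|\zeta|\le R,\quad h\ge0\bigr\},\\
 g=\tfrac14\kappa-b_1+\tfrac12b_1^2-\kappa\bigl(|a|^2+|b'|^2\bigr),
 \qquad \chi=hg+\kappa^{3/2}h^2 .
\end{gather*}
On the faces $b_1=\frac12$ and $|a|^2+|b'|^2=1$ we have $g\le-\kappa/2$, so $\chi\le0$ there for small $\kappa$. Also $\chi=0$ at $h=0$, and $\partial\chi/\partial b_1<0$ on $D$ for $h>0$.

Let $\Lambda$ be the Levi matrix of $\chi$ on the $(1,0)$-vectors $\bar L_1,\partial_\zeta$. We claim that it is positive definite on $D\cap\{h>0\}$. In the model \eqref{eq:model}, the functions $\zeta$ and $a+b\zeta$ are holomorphic coordinates, and one computes
\[
 \Lambda_{11}=h\,\bar L_1L_1g=h(1-2\kappa|\zeta|^2),\qquad
 |\Lambda_{12}|=h|g_{a_1}|\le2\kappa h,\qquad
 \Lambda_{22}=\tfrac12\kappa^{3/2}.
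\]
Fix $\kappa$ so small that also $\frac12(1-2\kappa R^2)\kappa^{3/2}>4\kappa^2R$. Then at $\varepsilon=0$ the matrix
\begin{equation}\label{eq:scaled}
 \begin{pmatrix}\Lambda_{11}/h&\Lambda_{12}/\sqrt h\\ \overline{\Lambda_{12}}/\sqrt h&\Lambda_{22}\end{pmatrix}
\end{equation}
is positive definite on the compact set $D$. It remains to check that \eqref{eq:scaled} is continuous in all variables, including $\varepsilon$, up to $h=0$.

Let $\alpha^j,\beta^j$ be the coframe dual to $A_j,B_j$. The $(1,0)$-forms are spanned by $\theta^j=\alpha^j+\zeta\beta^j$ and $\vartheta=\dd\zeta-p_j\beta^j$, and
\[
 2ih\,\beta^j=\theta^j-\bar\theta^j,\qquad
 2i\,\dd h=\vartheta-\bar\vartheta+(p_j-\bar p_j)\beta^j .
\]
By the first identity, $h$ times the $(1,0)$-part of a smooth form is smooth up to $h=0$. Since $p_j-\bar p_j$ is divisible by $h$, the second shows that $\partial h$ is smooth. Hence
\[
 \partial\chi=h\,\partial(\chi/h)+(\chi/h)\,\partial h
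 \qquad\text{and}\qquad
 \partial\bar\partial\chi=-\dd\partial\chi
\]
are smooth up to $h=0$, jointly in $\varepsilon$.

At $h=0$ the fields $L_1+p_1\partial_{\bar\zeta}$ and $\bar L_1+\bar p_1\partial_\zeta$ coincide. This real vector is a limit both of $(0,1)$-vectors and of $(1,0)$-vectors. So the $(1,1)$-form $\partial\bar\partial\chi$ vanishes when it is paired with itself, with $\partial_\zeta$ or with $\partial_{\bar\zeta}$. We therefore compute $\Lambda$ in the basis $\bar L_1+\bar p_1\partial_\zeta,\ \partial_\zeta$, which spans the same plane and is unchanged at $\varepsilon=0$. In this basis $\Lambda_{11}$ and $\Lambda_{12}$ are divisible by $h$. Thus \eqref{eq:scaled} is continuous, and the claim holds for small $\varepsilon$.

\medskip
\paragraph{\bf Step 4: holomorphic extension.}
Each point of $D\cap\{\chi>c\}$, $c\ge0$, is joined within this set to the face $b_1=-\delta$ by a segment parallel to the $b_1$-axis. We continue $f$ analytically along these segments, which gives a single-valued function. The set of points reached is open in $D$. It contains $D\cap W$, where the continuation agrees with $f$.

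Suppose that some point with $\chi>0$ is not reached. By compactness, there is such a point $q$ at which $\chi$ is largest. It lies outside $W$, so it is interior to $D$ by Step 3. Near $q$ the continuation is holomorphic on $\{\chi>\chi(q)\}$. The Levi form is positive on a complex two-plane, and hence on a complex tangent vector of the level set. By (LE), $q$ is reached, a contradiction.

Let $f^k$ be a component of $f$, and let $|\lambda|>\sup_W|f^k|$. The same argument extends $1/(f^k-\lambda)$, so the extension of $f^k$ omits the value $\lambda$. Now $g>0$ on the ball $O=\{|(a,b)|<\kappa/8\}$. We conclude that $f$ extends to a bounded holomorphic map on $O\times\C_+$.

\medskip
\paragraph{\bf Step 5: boundary values.}
By Fatou's theorem, $f$ has a boundary value $f^*\in L^\infty(O\times\R)$. In the equation $L_1f=0$ we may replace $\partial_\zeta$ by the derivative in $\re\zeta$. Letting $h\to0$, we find that the real vector field $L_1$ on $O\times\R$ annihilates $f^*$ as a distribution. So $f^*$ is invariant under its flow.

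Start at a point with $|(a,b)|<\delta$ and $|\zeta|<R$, and follow $-L_1$ for time $2\delta$. By \eqref{eq:model}, for small $\varepsilon$ the path stays in $|(a,b)|<4R\delta$, hence over $O$, and ends in $b_1<-\delta/2$. There, as for $|\zeta|>R-1$, the boundary values are continuous and lie in $\RP^n$. Thus $f^*$ agrees almost everywhere on $\{|(a,b)|<\delta\}\times\RP^1$ with a continuous map into $\RP^n$.

By the Poisson formula, $f$ extends continuously to this part of the boundary. Schwarz reflection now gives a continuous family of holomorphic maps $\CP^1\to\CP^n$, parametrized by the ball $|(a,b)|<\delta$. They have degree one where $b_1<-\delta/2$, and hence everywhere. So $\Psi_0\circ c_u$ lies in a line for all $u\in\cU$ near $u_0$. Since $\cU$ is transversal to $\cX$, the same holds for all $u\in\Sigma$ near $u_0$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
The five steps give $x_0\in U$, a contradiction. Hence $U=M$.

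If $M$ is complete and simply connected, the flat charts give a developing map $\Psi:M\to S^n$, which is a local diffeomorphism. By \eqref{eq:mobius}, it maps each geodesic injectively onto an open great-circle arc of length less than $\pi$. Any two points of $M$ lie on a geodesic. So $\Psi$ is injective, and its image $\Omega$ is open and convex.

The ends of each arc lie on $\partial\Omega$, since otherwise a geodesic ray would have finite length. Thus $\Omega$ contains no half of a great circle, and it is a bounded convex domain in some affine chart. Finally, $e^{2t}$ is a projective parameter taking the values $0$ and $\infty$ at the ends of each chord. This says that $t$ is Hilbert arclength.
\end{proof}

\section{Application: an algebraic example}\label{sec:example}

For $n\ge3$ the division property of Lemma~\ref{lem:divide} can be arranged without solving a boundary problem. Let $J$ be the skew matrix with $Je_2=e_3$, $Je_3=-e_2$ and $Je_k=0$ otherwise, and put
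\[
 \omega(\xi)=\varepsilon\,(\xi^1)^3/|\xi|^2 .
\]
This function is odd, one-homogeneous and invariant under $e^{\theta J}$. The construction below modifies Shen's navigation example \cite{ShenK0}, which has $|\xi|$ in place of $\omega(\xi)$.

\begin{theorem}\label{thm:example}
For $n\ge3$ and small $\varepsilon\ne0$, the equation
\begin{equation}\label{eq:example}
 F\bigl(x,\ \xi+\omega(\xi)Jx\bigr)
 =\frac{\sqrt{(1-|x|^2)|\xi|^2+\langle x,\xi\rangle^2}}{1-|x|^2}
\end{equation}
defines a complete, reversible, real-analytic Finsler metric on the unit ball with $\K=-1$. It is not isometric to a Hilbert metric.
\end{theorem}

\begin{proof}
For $|x|<2$ and small $\varepsilon$, the map $\xi\mapsto y=\xi+\omega(\xi)Jx$ differs from the identity by a contraction. So it is an odd analytic diffeomorphism of $\R^n\setminus\{0\}$. Consider the curves
\[
 \gamma(t)=e^{t\omega(\xi)J}(x+t\xi),
\]
which have initial data $(x,y)$. By the invariance of $\omega$, a shift of time by $t_1$ gives the curve with data $\gamma(t_1)$ and $e^{t_1\omega J}\xi$. They are therefore the geodesics of the reversible spray
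\[
 G(x,y)=-\omega(\xi)J\xi-\tfrac12\omega(\xi)^2J^2x .
\]

A Jacobi field vanishing at $t=0$ comes from a variation $\xi'$ of $\xi$. With $\omega'=\dd\omega_\xi(\xi')$, it is
\[
 Y(t)=t\,e^{t\omega J}\bigl(\xi'+\omega'Jx+t\,\omega'J\xi\bigr).
\]
Since $\dd\omega_\xi(J\xi)=0$, the field $Y(t)/t$ comes from varying $x$ by $\xi'+\omega'Jx$ and $\xi$ by $\omega'J\xi$. So Lemmas~\ref{lem:divide} and~\ref{lem:convex} and Proposition~\ref{prop:metric} apply to the unit ball. Because $|\gamma(t)|=|x+t\xi|$, the exit times are those of the line $x+t\xi$. Thus \eqref{eq:F} is \eqref{eq:example}.

The $e_1\wedge e_3$ component of $G(0,y)\wedge y$ is $\varepsilon(y^1)^4y^2/|y|^2$, which is not a polynomial. Hence $F$ is not projectively flat near the origin in any chart.
\end{proof}

\end{document}
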